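\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Surf}{\mathsf{Surfaces}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\mathcal{T}r}
\newcommand{\area}{\operatorname{area}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ct}{\chi^{(2)}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bg}{\boldsymbol{\gamma}}

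\title{Unitary Integrals over Surface Groups\\ and Subgroups of Mapping Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Magee and Puder expressed the moments of words in Haar unitary matrices as sums over surfaces mapping to a bouquet of circles, weighted by $L^2$-Euler characteristics of subgroups of mapping class groups. We prove that the same formula gives the complete large $n$ expansion when the free group is replaced by the fundamental group of any closed surface of negative Euler characteristic.

For orientable surfaces, this identifies every coefficient in the expansion of a product of Wilson loops under the Atiyah--Bott--Goldman measure. It follows that the coefficients are integers, that traces have Gaussian limits, and that the expected trace of $\gamma$ is $O(n^{1-2\mathrm{cl}(\gamma)})$, as Magee predicted.
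\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a closed connected surface with $\chi(S)<0$. Its fundamental group has a presentation
\begin{equation}\label{eq:pres}
\pi=\langle a,b,x_1,\ldots,x_r\mid R\rangle,\qquad R=[a,b]R',\qquad r\ge1,
\end{equation}
where $R'=[x_1,x_2]\cdots[x_{r-1},x_r]$ if $S$ is orientable and $R'=x_1^2\cdots x_r^2$ otherwise. Let $Q_t$ be the heat kernel of $\SU(n)$. Consider the probability measure on $\SU(n)^{r+2}$ with density proportional to $Q_t(R)$. For large $n$ it converges, as $t\to0$, to a measure $\mu_n$ on $\mathrm{Hom}(\pi,\SU(n))$; see Section \ref{sec:trunc}. When $S$ is orientable, Sengupta \cite[Theorem 1]{Sen} proved that $\mu_n$ projects to the normalized symplectic volume of Atiyah, Bott and Goldman \cite{AB,Gol}.

\subsubsection*{Expected products of traces}

For a tuple $\bg=(\gamma_1,\ldots,\gamma_\ell)$ of elements of $\pi$, put
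\[
\Tr_{\bg}(n)=\int\tr\phi(\gamma_1)\cdots\tr\phi(\gamma_\ell)\,d\mu_n(\phi).
\]
For a free group with Haar measure, Magee and Puder \cite{MP} gave a topological meaning to every coefficient in the $1/n$ expansion of the corresponding integral. For orientable $S$, Magee proved that $\Tr_\gamma(n)$ has an asymptotic expansion with rational coefficients \cite{Ma1}, and that it is bounded if $\gamma\ne1$ \cite{Ma2}. In \cite[\S1.2]{Ma2} he raised the problem of understanding the coefficients, and guessed that the decay is controlled by commutator length in $\pi$. We determine all the coefficients and confirm this guess.

Our arguments apply to every group of the form
\begin{equation}\label{eq:amalgam}
\pi=F_1*_CF_2,\qquad C=\langle c\rangle,\qquad c=c_1=c_2,
\end{equation}
where $F_1,F_2$ are finitely generated free groups, $1\ne c_k\in F_k$, and $c_1$ is not a proper power. For \eqref{eq:pres}, take $c_1=[a,b]$ and $c_2=R'^{-1}$.

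\subsubsection*{Surfaces and their stabilizers}

Let $X$ be a based $K(\pi,1)$, for instance $X=S$. The following definition is that of \cite{MP}, with $X$ in place of the bouquet.

\begin{defn}
A pair $(\Sigma,f)$ is \emph{admissible} for $\bg$ if $\Sigma$ is a compact oriented surface with no closed components and with $\ell$ numbered, based boundary circles, and $f\colon\Sigma\to X$ sends the $i$th circle to a based loop representing $\gamma_i$. Two pairs are equivalent if they differ by an orientation preserving homeomorphism and a homotopy, both respecting the base points. The set of classes is $\Surf(\bg)$.

The mapping class group $\MCG(\Sigma)$, which fixes $\partial\Sigma$ pointwise, acts on based homotopy classes of maps. We write $\MCG(f)$ for the stabilizer of the class of $f$.
\end{defn}

The $L^2$-Euler characteristic $\ct(\Gamma)=\sum_p(-1)^pb_p^{(2)}(\Gamma)$ of a group is defined whenever its $L^2$-Betti numbers have finite sum. We call $f$ \emph{incompressible} if it sends no homotopically non-trivial simple closed curve to a nullhomotopic loop.

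\begin{thm}\label{thm:stab}
Let $\pi$ be as in \eqref{eq:amalgam} and let $(\Sigma,f)$ be admissible. Then $\ct(\MCG(f))$ is defined and is an integer. If $f$ is incompressible, then $\MCG(f)$ has a finite classifying space, and $\ct(\MCG(f))$ is its ordinary Euler characteristic.
\end{thm}

\subsubsection*{Main result}

\begin{thm}[Main Theorem]\label{thm:main}
Let $S$ be a closed surface with $\chi(S)<0$, and let $\bg$ be a tuple of elements of $\pi_1(S)$. For every integer $M$, as $n\to\infty$,
\begin{equation}\label{eq:main}
\Tr_{\bg}(n)=\sum_{\substack{[(\Sigma,f)]\in\Surf(\bg)\\ \chi(\Sigma)\ge-M}}\ct(\MCG(f))\,n^{\chi(\Sigma)}+O(n^{-M-1}).
\end{equation}
Only finitely many terms of the sum are non-zero.
\end{thm}

In particular, the coefficients are integers, and only exponents congruent to $\ell$ modulo $2$ occur. Let $\chi_{\max}(\bg)$ be the largest Euler characteristic of an admissible surface. Let $\mathrm{cl}$ denote commutator length in $\pi_1(S)$.

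\begin{cor}\label{cor:cl}
We have $\Tr_{\bg}(n)=O(n^{\chi_{\max}(\bg)})$. In particular, $\Tr_\gamma(n)=O(n^{1-2\mathrm{cl}(\gamma)})$.
\end{cor}

Indeed, an admissible surface for a single element $\gamma$ is connected and has genus at least $\mathrm{cl}(\gamma)$.

\begin{cor}\label{cor:gauss}
Let $\delta_1,\ldots,\delta_s\in\pi_1(S)\setminus\{1\}$ be non-powers, with $\delta_i$ not conjugate to $\delta_k^{\pm1}$ for $i\ne k$. Under $\mu_n$, the variables $\tr\phi(\delta_i^j)/\sqrt j$, for $j\ge1$, converge in finite dimensional distributions to independent standard complex Gaussians.
\end{cor}

\subsubsection*{General amalgams}

Theorem \ref{thm:main} comes from a statement about all the groups \eqref{eq:amalgam}. Let $s_{\lambda,\mu}$ be the irreducible character of $\U(n)$ with highest weight $(\lambda_1,\lambda_2,\ldots,0,\ldots,-\mu_2,-\mu_1)$. Truncate the Fourier series of the Dirac mass at the identity:
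\[
D_K=\sum_{|\lambda|+|\mu|\le K}s_{\lambda,\mu}(1)\,s_{\lambda,\mu}.
\]
Represent each $\gamma_i$ by a fixed word in $F_1*F_2$. Substitute independent Haar elements of $\U(n)$ for the generators, and put
\[
I_K(\bg)=\E\bigl[\tr\gamma_1\cdots\tr\gamma_\ell\cdot D_K(c_1c_2^{-1})\bigr],\qquad I_K(\emptyset)=\E\bigl[D_K(c_1c_2^{-1})\bigr].
\]

\begin{thm}\label{thm:amalgam}
Let $\pi$ be as in \eqref{eq:amalgam}. For every $\bg$ and $M$, the sum in \eqref{eq:main} has finitely many non-zero terms. For each sufficiently large $K$, it equals $I_K(\bg)/I_K(\emptyset)+O(n^{-M-1})$.
\end{thm}

\subsubsection*{Examples}

For simple curves, the expansion can be computed independently with characters.
\begin{itemize}
\item Let $S$ be orientable of genus $2$ and let $c=[a,b]$. A commutator of Haar elements has density $p=\sum_\rho\chi_\rho/\dim\rho$, so Pieri's rule gives
\[
\Tr_c(n)=\frac{\int p^2\tr}{\int p^2}=\frac{2n^{-1}+10n^{-3}+\cdots}{1+2n^{-2}+\cdots}=\frac2n+\frac6{n^3}+\cdots.
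\]
The curve $c$ bounds two one-holed tori. Each has three connected double covers, and gluing the other torus to one boundary circle of such a cover gives an admissible surface of genus $2$. These $2+6$ surfaces are $\pi_1$-injective, so each has weight $1$ (Section \ref{sec:scl}).

\item Let $S$ be orientable of genus $g$. Then $\Tr_{a,a^{-1}}(n)=1+2n^{2-2g}+\cdots$. The first term comes from an annulus. The second comes from $S$ cut along $a$, with its two orientations.
\end{itemize}

\subsection{Related lines of work}

\paragraph{I. Free groups.} We use the main theorem of \cite{MP} for each of $F_1$, $F_2$ and $C$. We also follow its strategy of letting $\MCG(f)$ act on a contractible complex of transverse maps. Our proof of Theorem \ref{thm:contr} adapts the depth filtration and H-moves of \cite[\S3.5]{MP} to arbitrary actions on trees.

The new difficulty is that transverse arcs and curves can wind around $C$ any number of times. A single pair $(\Sigma,f)$ can then have infinitely many orbits of cells with non-zero weight. We overcome this by proving that the subcomplex of bounded winding is already contractible (Theorem \ref{thm:bounded}).

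\paragraph{II. Surface groups.} Following \cite{Ma1,Ma2}, Dahlqvist \cite{Dah} proved that normalized Wilson loops converge in probability, using a formula of L\'evy \cite{Lev}. For orientable surfaces, truncations like Proposition \ref{prop:trunc} appear in \cite{Ma1,Dah}. We give a short proof that also covers non-orientable surfaces. Lemma \ref{lem:band} is a version of the idea, used in \cite{Ma2,MS}, that a surface with no cancelling pair of relators has small Euler characteristic.

\paragraph{III. Two dimensional Yang--Mills theory.} The measure $\mu_n$ is the zero area limit of the Yang--Mills measure \cite{Wit}. Gross and Taylor \cite{GT} described its large $n$ expansion by branched covers with additional singularities. Cordes, Moore and Ramgoolam \cite{CMR} related the partition function to Euler characteristics of Hurwitz spaces. The Wick ordering of traces that we use is implicit in \cite{GT} and explicit in \cite{Dah}.

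\subsection{Paper organization}

Section \ref{sec:formula} writes $I_K(\bg)$ as a signed sum over layered surfaces and reduces the main results to Theorem \ref{thm:single}, which concerns a single pair $(\Sigma,f)$. Section \ref{sec:complex} constructs a complex and proves the two contractibility theorems. Section \ref{sec:action} studies the action of $\MCG(f)$ on it and finishes the proofs. Section \ref{sec:appl} contains applications, and Section \ref{sec:open} lists what remains open.

\begin{rem}
For orientable $S$, multiplying $\phi$ by a Haar-random character of $\pi$ gives a random representation into $\U(n)$. For large $n$ this does not change $\Tr_{\bg}(n)$. If $\sum_i[\gamma_i]=0$ in $H_1(S)$, the character cancels. Otherwise both expectations vanish, by invariance under the center.
\end{rem}

\section{A formula for $\Tr_{\bg}(n)$ using layered surfaces}\label{sec:formula}

\subsection{Truncating the character expansion}\label{sec:trunc}

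In this subsection $R$ is as in \eqref{eq:pres} and all integrals are over $\SU(n)$.

\begin{lem}\label{lem:tail}
Let $\rho$ be an irreducible representation of $\SU(n)$ of dimension $d$. Let $\Phi$ be a monomial of degree at most $D$ in the entries of the generators and their complex conjugates. Then $\bigl|d\int\Phi\,\chi_\rho(R)\bigr|\le n^{6D}/d$.
\end{lem}

\begin{proof}
Put $m=n^{2D}$. Let $\SU(n)$ act on $d\times d$ matrices by $U(x)Z=\rho(x)Z\rho(x)^{-1}$ or by $U(x)Z=\rho(x)Z\rho(x)^T$. For a monomial $\varphi$ of degree at most $D$ in one matrix, put $P=\int\varphi(x)U(x)\,dx$.

The monomial $\varphi$ is a matrix coefficient of a representation $W$ of dimension at most $n^D$. So $P$ is a contraction supported on the sum $\mathcal E$ of the isotypic components of $U$ whose types occur in $W^*$. An irreducible representation $\tau$ has multiplicity at most $\dim\tau$ in $U$, hence $\dim\mathcal E\le m$.

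For any orthonormal basis $(E_k)$ of $\mathcal E$, Schur's lemma gives $\sum_kE_kE_k^*=(\dim\mathcal E/d)I$. Therefore
\[
\|Z\|_{\mathrm{op}}\le\sqrt{m/d}\,\|Z\|_2\qquad(Z\in\mathcal E),
\]
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. For the first action, and a second monomial $\psi$,
\[
\iint\varphi(x)\psi(y)\rho([x,y])\,dx\,dy=\sum_kP(E_k)\int\psi(y)\langle\rho(y),E_k\rangle\rho(y)^{-1}dy.
\]
The scalar function in the last integral has $L^2$-norm at most $d^{-1/2}$. By Plancherel's theorem, that integral has Hilbert--Schmidt norm at most $1/d$. So the left side has Hilbert--Schmidt norm at most $m^{3/2}d^{-3/2}$. For the second action, comparing entries gives
\[
\int\varphi(x)\rho(x^2)\,dx=\sum_kP(E_k)\overline{E_k},
\]
which has Hilbert--Schmidt norm at most $m^{3/2}d^{-1/2}$.

Now $\int\Phi\,\chi_\rho(R)=\tr(M_1M_2M_3)$. Here $M_1$ comes from $[a,b]$, $M_2$ comes from the first commutator or square of $R'$, and $\|M_3\|_{\mathrm{op}}\le1$. The trace is at most $\|M_1\|_2\|M_2\|_2\le m^3d^{-2}$ in absolute value.
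\end{proof}

By \cite[Theorem 2]{GLM}, for each $s>0$ the sum $\zeta_n(s)=\sum_\rho(\dim\rho)^{-s}$ tends to $1$ as $n\to\infty$. For large $n$ and every polynomial $\Phi$, dominated convergence then gives
\begin{equation}\label{eq:heat}
\lim_{t\to0}\int\Phi\,Q_t(R)=\sum_\rho\dim\rho\int\Phi\,\chi_\rho(R).
\end{equation}
For $\Phi=1$ this is within $\zeta_n(1)-1$ of $1$. Thus $\mu_n$ exists. It is supported on $\{R=1\}$, because $Q_t\to0$ uniformly outside every neighborhood of the identity.

\begin{prop}\label{prop:trunc}
For every $M$ and every sufficiently large $K$, we have $\Tr_{\bg}(n)=I_K(\bg)/I_K(\emptyset)+O(n^{-M-1})$.
\end{prop}

\begin{proof}
Take $\Phi=\prod_i\tr\gamma_i$ or $\Phi=1$ in \eqref{eq:heat}. By Lemma \ref{lem:tail}, the terms with $\dim\rho>n^A$ contribute at most $n^{D'-A/2}\zeta_n(1/2)$, where $D'$ depends only on the words. Fix a large integer $A$.

Write the highest weight of $\rho$ as $\sum_ik_i\omega_i$ in terms of fundamental weights. Weyl's dimension formula is increasing in each $k_i$. For large $n$, the bound $\dim\rho\le n^A$ therefore forces $k_i=0$ for $A<i<n-A$, and $k_i\le A$ for all $i$. So $\chi_\rho$ is the restriction of some $s_{\lambda,\mu}$ with $|\lambda|+|\mu|\le A^2(A+1)$.

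Fix $K\ge A^2(A+1)$. For large $n$, the characters in $D_K$ have distinct restrictions to $\SU(n)$. Moreover, a monomial of degree less than $n$ has the same integral over $\SU(n)$ and over $\U(n)$: either it is invariant under scalars, or both integrals vanish. Hence the terms of \eqref{eq:heat} that occur in $D_K$ add up to $I_K(\bg)$ and $I_K(\emptyset)$, respectively. Divide the two estimates.
\end{proof}

Theorem \ref{thm:main} thus follows from Theorem \ref{thm:amalgam}. From now on $\pi$ is any group as in \eqref{eq:amalgam}. We choose bases of $F_1$ and $F_2$ in which $c_1$ and $c_2$ are cyclically reduced.

\subsection{The formula for free groups}

It is convenient to replace maps by bundles. For a discrete group $H$, an \emph{$H$-manifold} is a compact oriented manifold $Y$ with a principal $H$-bundle $\widehat Y\to Y$. An $H$-surface \emph{bounded by} a closed one dimensional $H$-manifold comes with an identification of its boundary with that manifold, and isomorphisms must respect this identification. Surfaces have no closed components unless we say otherwise.

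Let $\Aut(Y)$ be the group of isotopy classes of automorphisms of $Y$, and put
\[
\wt(Y)=\ct(\Aut(Y))\,n^{\chi(Y)}.
\]
Bundles are classified by maps to $K(H,1)$. So if the boundary circles have holonomies $h_1,\ldots,h_k$, then the isomorphism classes of $H$-surfaces form the set $\Surf(h_1,\ldots,h_k)$, and $\Aut(Y)=\MCG(f)$.

We use two standard facts \cite[Theorems 6.54 and 7.2]{Lu}.
\begin{itemize}
\item[(L1)] Passing to a subgroup of finite index multiplies all $L^2$-Betti numbers by the index, and $\ct$ is multiplicative on direct products.
\item[(L2)] A group with an infinite normal abelian subgroup is \emph{$L^2$-acyclic}, meaning that all its $L^2$-Betti numbers vanish.
\end{itemize}

\begin{thm}[{\cite[Theorems 1.4 and 1.7]{MP}}]\label{thm:MP}
Let $H$ be a finitely generated free group and $h_1,\ldots,h_k\in H$. For large $n$, the integral $\E[\prod_i\tr h_i]$ is a rational function of $n$. Its Laurent series is $\sum_Y\wt(Y)$, summed over $\Surf(h_1,\ldots,h_k)$. Every weight is defined, and only finitely many non-zero weights have a given exponent.
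\end{thm}

Trivial words are allowed here. A circle of trivial holonomy may bound a disc, which contributes the factor $\tr1=n$. If it does not, its Dehn twist is central of infinite order, and the weight vanishes by (L2).

\subsection{Cross-sections and layered surfaces}\label{sec:layer}

Write each $\gamma_i$ as a non-empty product of pairs $u_sv_s$, where $u_s\in F_1$ and $v_s\in F_2$ may be trivial. Let $L$ be the total number of pairs. Let $B$ be the union of $\ell$ circles, divided by $2L$ \emph{marked points} into intervals that spell these words.

The $u$-intervals form an $F_1$-manifold $B_1$, and the $v$-intervals form an $F_2$-manifold $B_2$. Both are trivialized at the marked points, and their holonomies are the $u_s$ and the $v_s$. Thus $B$ is a $\pi$-manifold, and $\Surf(\bg)$ is the set of $\pi$-surfaces bounded by $B$.

\begin{defn}
A \emph{cross-section} $o$ is a one dimensional $C$-manifold made of $L$ arcs and some closed curves. The arcs match the initial points of the $u$-intervals with their terminal points, and the bundle is trivialized at these points.

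Each component has holonomy $c^j$ for some $j\in\mathbb Z$, called its \emph{winding}. The \emph{area} of $o$ is the sum of the absolute values of the windings. We call $o$ \emph{regular} if no closed curve has winding $0$.
\end{defn}

Up to isomorphism, there are finitely many regular cross-sections of each area. Consider a circle of winding $j\ne0$, and choose a $C$-equivariant monotone map from its bundle to $\mathbb R$. The automorphism group of the circle deformation retracts to the subgroup preserving this map, which is cyclic of order $|j|$. So the automorphism group of a regular cross-section $o$ has contractible components. Its group of components $W(o)$ has order $\prod_j|j|^{m_j}m_j!$, where $m_j$ counts the closed curves of winding $j$.

Suppose that $o$ lies in the boundary of an $F_1$-, $F_2$- or $C$-surface. A \emph{cup} is an annular component bounded by two closed curves of $o$, over which their $C$-bundle extends as a sub-bundle. The windings of the two curves must be $j$ and $-j$. If $j\neq0$, they bound exactly $|j|$ cups, distinguished by the holonomy of a crossing arc in $C/\langle c^j\rangle$. Each has weight $1$.

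Write $\bar o$ for $o$ with the opposite orientation. A $C$-surface $N$ bounded by $o\cup\bar o'$ is a \emph{product} if it consists of $L$ bigons and of annuli joining $o$ to $o'$. If $N$ has no cup and no disc bounded by a closed curve, then
\begin{equation}\label{eq:layer}
\chi(N)\le L,\quad\text{with equality if and only if $N$ is a product.}
\end{equation}
Indeed, at most $L$ components contain arcs, and all other components have $\chi\le0$.

\begin{defn}
A \emph{layered surface} $\bS$ of length $\kappa\ge0$ consists of regular cross-sections $o_0,\ldots,o_\kappa$ and the following \emph{pieces}:
\begin{itemize}
\item an $F_2$-surface $Y_2$ bounded by $o_0\cup B_2$;
\item for $1\le i\le\kappa$, a $C$-surface $N_i$ bounded by $o_i\cup\bar o_{i-1}$, which is not a product;
\item an $F_1$-surface $Y_1$ bounded by $B_1\cup\bar o_\kappa$.
\end{itemize}
No piece has a cup or a closed component. We put $\area(\bS)=\max_i\area(o_i)$.
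\end{defn}

Gluing the pieces gives a $\pi$-surface $\Sigma$ bounded by $B$, with
\begin{equation}\label{eq:chi}
\chi(\Sigma)=\chi(Y_1)+\chi(Y_2)-L+\sum_{i=1}^\kappa(\chi(N_i)-L).
\end{equation}
This surface may have closed components. If it has none, we call $\bS$ \emph{open}. Since $\chi(Y_k)\le L$, we always have $\kappa\le L-\chi(\Sigma)$.

Isomorphisms of layered surfaces fix $B$ and respect the pieces, but may move points of the cross-sections. Let $\Aut(\bS)$ be the group of components of the automorphism group. Restriction to the cross-sections is a fibration whose base has contractible components. This gives an exact sequence
\begin{equation}\label{eq:exact}
1\to\prod_{\text{pieces }Y}\Aut(Y)\to\Aut(\bS)\to\prod_{i=0}^\kappa W(o_i).
\end{equation}
By (L1) we may define $\wt(\bS)=\ct(\Aut(\bS))\,n^{\chi(\Sigma)}$.

Fix the cross-sections. The finite group $\prod_iW(o_i)$ acts on the tuples of isomorphism classes of pieces. Its orbits are the isomorphism classes of layered surfaces, and its stabilizers are the images of the last map in \eqref{eq:exact}. So (L1) and \eqref{eq:chi} give
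\begin{equation}\label{eq:orbit}
\sum_{\bS}\wt(\bS)=\frac{n^{-(\kappa+1)L}}{\prod_i|W(o_i)|}\sum_{\text{tuples}}\wt(Y_1)\wt(N_\kappa)\cdots\wt(N_1)\wt(Y_2).
\end{equation}

\subsection{The truncated integral as a Laurent series}

\begin{thm}\label{thm:layered}
For every $K$, as Laurent series in $1/n$,
\[
I_K(\bg)=\sum_{\area(\bS)\le K}(-1)^{\kappa(\bS)}\wt(\bS).
\]
Only finitely many non-zero terms have a given exponent. The statement includes the case $\ell=L=0$.
\end{thm}

\begin{proof}
Let $V=\mathbb C^n$, and let $s^+$ be the pair that follows $s$ on its circle. Define operators on $V^{\otimes L}$ by
\[
\mathbf u_{p,q}=\prod_s(u_s)_{p_s,q_s},\qquad \mathbf v_{q,p}=\prod_s(v_s)_{q_s,p_{s^+}}.
\]
Then $\prod_i\tr\gamma_i=\tr(\mathbf{uv})$.

Let $o$ be a regular cross-section whose $s$th arc has winding $k_s$ and runs from the start of $u_s$ to the end of $u_{\sigma(s)}$. For $z\in\U(n)$, put
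\[
e_o(z)_{p,q}=\prod_s(z^{k_s})_{p_s,q_{\sigma(s)}}\cdot\sum_{\mathcal M}\ \prod_{\text{pairs of }\mathcal M}(-|j|)\prod_{\text{unpaired curves}}\tr z^j.
\]
Here $j$ denotes winding, and $\mathcal M$ runs over the partial matchings of the closed curves that pair opposite windings. The sum over $\mathcal M$ is the Wick ordered product of the traces.

The function $D_K(z'z^{-1})$ is the reproducing kernel of the space of polynomials of degree at most $K$ in the entries of $z$ and $z^*$. Let $\mathcal H_K$ be the space of conjugation equivariant maps $\U(n)\to\mathrm{End}(V^{\otimes L})$ with entries in that space. By the first fundamental theorem of invariant theory, $\mathcal H_K$ is spanned by the terms with $\mathcal M=\emptyset$ in the $e_o$ of area at most $K$. The other terms correspond to cross-sections of smaller area, so the $e_o$ themselves span $\mathcal H_K$.

The function $h(z)=\E[\mathbf u\,D_K(c_1z^{-1})]$ lies in $\mathcal H_K$. It satisfies
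\[
I_K(\bg)=\E[\tr(h(c_2)\mathbf v)],\qquad\int\tr(he_o^*)\,dz=\E[\tr(\mathbf u\,e_o(c_1)^*)].
\]
Index vectors and matrices by the regular cross-sections of area at most $K$, and put
\[
m_1(o)=\E[\tr(\mathbf u\,e_o(c_1)^*)],\qquad G(o,o')=\int\tr(e_oe_{o'}^*)\,dz,\qquad m_2(o)=\E[\tr(e_o(c_2)\mathbf v)].
\]
If $G$ is invertible, expanding $h$ in the $e_o$ gives $I_K(\bg)=m_1^TG^{-1}m_2$.

Apply Theorem \ref{thm:MP} to $F_1$, $C$ and $F_2$. A pair of $\mathcal M$ contributes $-|j|$, which is minus the number of cups on that pair. The sum over $\mathcal M$ is therefore an inclusion--exclusion over sets of cups. Hence $m_1(o)$, $G(o,o')$ and $m_2(o)$ are the total weights of the surfaces without cups bounded by $B_1\cup\bar o$, by $o\cup\bar o'$ and by $o\cup B_2$, respectively.

Products exist only when $o=o'$. In that case there are $|W(o)|$ of them, each of weight $n^L$. By \eqref{eq:layer}, we can write $G=n^L(\Delta+J)$, where $\Delta=\mathrm{diag}(|W(o)|)$ and $J=O(1/n)$ counts the non-products. So $G$ is invertible for large $n$, and
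\[
G^{-1}=n^{-L}\sum_{\kappa\ge0}(-1)^\kappa\Delta^{-1}(J\Delta^{-1})^\kappa.
\]
Substitute this in $m_1^TG^{-1}m_2$ and use \eqref{eq:orbit}. The finiteness statement follows from that in Theorem \ref{thm:MP}.
\end{proof}

\subsection{Removing closed components}

Let $E_K$ be the part of the sum in Theorem \ref{thm:layered} that comes from open layered surfaces. Put $z_0=1$, and $z_k=I_k(\emptyset)-I_{k-1}(\emptyset)$ for $k\ge1$.

\begin{lem}\label{lem:closed}
We have $I_K(\bg)=\sum_{k=0}^Kz_kE_{K-k}$.
\end{lem}

\begin{proof}
Separate the closed components of a layered surface from the others. In each of the two parts, delete the layers that are products. We obtain:
\begin{itemize}
\item an open layered surface, whose cross-sections have areas $a_0,\ldots,a_p$;
\item a layered surface with empty boundary, whose cross-sections have areas $b_0,\ldots,b_q$;
\item a path from $(0,0)$ to $(p,q)$ with $\kappa$ steps from $\{(1,0),(0,1),(1,1)\}$, which records the parts in which each layer is not a product.
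\end{itemize}
This correspondence is a bijection, and weights multiply. The area condition says that the path stays in $\{(i,j):a_i+b_j\le K\}$. It suffices to show that the sum of $(-1)^{\kappa-p-q}$ over such paths is $1$ if $\max a_i+\max b_j\le K$, and $0$ otherwise.

This is clear if $p=0$ or $q=0$. In general, the sums $\theta(i,j)$ for paths ending at $(i,j)$ satisfy
\[
\theta(i,j)=\mathbf 1[a_i+b_j\le K]\,\bigl(\theta(i-1,j)+\theta(i,j-1)-\theta(i-1,j-1)\bigr).
\]
The indicator of $\max_{i'\le i}a_{i'}+\max_{j'\le j}b_{j'}\le K$ satisfies the same recursion. If $a_i$ is not a new maximum, the last two terms cancel and the identity follows. The case in which $b_j$ is not a new maximum is symmetric. If both are new maxima, both sides equal $\mathbf 1[a_i+b_j\le K]$.
\end{proof}

\subsubsection*{Reduction to a single pair}

\begin{thm}\label{thm:single}
For every $\bg$ and $M$ there is $K_0$ with the following property. Let $[(\Sigma,f)]\in\Surf(\bg)$ satisfy $\chi(\Sigma)\ge-M$, and let $K\ge K_0$. Then $\ct(\MCG(f))$ is defined, and
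\[
\ct(\MCG(f))=\sum_{\bS}(-1)^{\kappa(\bS)}\ct(\Aut(\bS)),
\]
where $\bS$ runs over the layered surfaces of area at most $K$ that glue to $(\Sigma,f)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:amalgam} assuming Theorem \ref{thm:single}]
Let $P$ be the sum in \eqref{eq:main}. By Theorems \ref{thm:layered} and \ref{thm:single}, it has finitely many non-zero terms, and $E_K=P+O(n^{-M-1})$ for $K\ge K_0$. Both $P$ and all the $E_K$ are $O(n^\ell)$. By conjugation invariance,
\[
z_k=\sum_{|\lambda|+|\mu|=k}\E[s_{\lambda,\mu}(c_1)]\,\E[s_{\lambda,\mu}(c_2^{-1})].
\]
The character $s_{\lambda,\mu}$ is a fixed polynomial in traces of non-zero powers \cite{Koi}, so the second factor is $O(1)$ by Theorem \ref{thm:MP}. For $c_1=[a,b]$, the first factor is $1/s_{\lambda,\mu}(1)=O(n^{-k})$. For any non-power $c_1$, it is $O(n^{-k/6})$ by \cite[Theorem 3.1]{MS}.

Thus $I_K(\emptyset)=1+O(1/n)$. For large $K$, the terms of Lemma \ref{lem:closed} with $K-k<K_0$ are negligible, and so $I_K(\bg)=I_K(\emptyset)P+O(n^{-M-1})$.
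\end{proof}

\section{A complex of transverse systems}\label{sec:complex}

\subsection{Systems for an action on a tree}

Let a group $H$ act on a tree $T$, preserving a proper coloring of the vertices by types $1$ and $2$. Order the vertices by setting $u<v$ when they are adjacent and $u$ has type $1$.

Let $Y$ be an $H$-surface with finitely many marked points on its boundary. We call the components of the rest of $\partial Y$ \emph{corners}. Assume that the lifts of the corners to $\widehat Y$ are labelled equivariantly by vertices of $T$, with adjacent labels on the two sides of each marked point.

\begin{defn}
A \emph{system} consists of a properly embedded compact $1$-manifold $\Lambda\subset Y$, whose boundary is the set of marked points, and an equivariant labelling $\varphi$ of the components of $\widehat Y\setminus\widehat\Lambda$ by vertices of $T$. The labelling extends that of the boundary and takes adjacent values on the two sides of $\widehat\Lambda$.

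The components of $Y\setminus\Lambda$ are \emph{zones}. A \emph{cup} is an annular zone between two closed curves across which the labels read $u,v,u$. A system is \emph{tight} if it has no cup and no nullhomotopic closed curve. The set of isotopy classes of tight systems is $\T(Y)$.
\end{defn}

We write $\varphi\le\psi$ if this holds wherever both labellings are defined.

\begin{lem}\label{lem:straight}
\begin{enumerate}
\item Erasing the discs bounded by closed curves, and then cancelling cups, turns any system $\varphi$ into a well defined element $[\varphi]\in\T(Y)$.
\item There is a partial order on $\T(Y)$ such that $x\le y$ if and only if $x=[\varphi]$ and $y=[\psi]$ for some systems $\varphi\le\psi$.
\item A chain $x_0<\cdots<x_\kappa$ is realized by tight systems $\varphi_0\le\cdots\le\varphi_\kappa$ whose $1$-manifolds meet only at the marked points. The realization is unique up to isotopy, and $\kappa\le\#\{\text{corners}\}-\chi(Y)$.
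\end{enumerate}
\end{lem}

\begin{proof}
Give $Y$ a hyperbolic metric with strictly convex boundary. Given $\varphi$, erase the discs, move each arc to its geodesic, and collapse each family of parallel curves onto its closed geodesic. The result is a labelling $\varphi^\flat$, defined off a disjoint union of geodesics. Cancelling a cup does not change $\varphi^\flat$.

Conversely, $\varphi^\flat$ determines a unique tight system up to isotopy. Replace each closed geodesic by parallel curves that follow the segment of $T$ between the labels on its two sides. This is equivariant, because the holonomy of the geodesic fixes both ends of the segment. This proves (1).

Order $\T(Y)$ by the inequality $x^\flat\le y^\flat$. Suppose that $\varphi\le\psi$. Shrinking the type $2$ region of $\varphi$ slightly makes the two $1$-manifolds disjoint away from their endpoints. Straightening their union computes both $\varphi^\flat$ and $\psi^\flat$, so $\varphi^\flat\le\psi^\flat$.

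Now suppose that $x^\flat\le y^\flat$. Their geodesics cannot cross, since the labels around a crossing would form a $4$-cycle in $T$. So for a chain, the tuple $(x_0^\flat,\ldots,x_\kappa^\flat)$ is defined off a family of non-crossing geodesics. Its values are monotone sequences of vertices. These sequences are the vertices of the tree obtained by dividing every edge of $T$ into $\kappa+1$ parts. The recipe above, applied in that tree, gives the realization and its uniqueness. This also completes the proof of (2).

Finally, the regions between consecutive systems are not products. Let $2L$ be the number of marked points. Then \eqref{eq:layer} and \eqref{eq:chi} apply, with $Y_1$ the type $1$ region of $\varphi_\kappa$ and $Y_2$ the type $2$ region of $\varphi_0$. Each disc component of $Y_1$ or $Y_2$ contains a corner, which gives the bound on $\kappa$.
\end{proof}

We identify a poset with its order complex and use the following standard tools \cite[\S1]{Qui}, \cite[\S10]{Bj}.
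\begin{itemize}
\item[(P1)] Pointwise comparable poset maps are homotopic.
\item[(P2)] A poset map $F\colon P\to Q$ is a homotopy equivalence if every $F^{-1}(Q_{\ge q})$ is contractible.
\item[(P3)] If a downward closed subset of $P\times Q$ has contractible fibers over every element of $P$ and of $Q$, then $P\simeq Q$.
\item[(P4)] Assign to each simplex of a complex a contractible subcomplex of a second complex, preserving inclusions. Then some map is carried by this assignment, and any two such maps are homotopic.
\end{itemize}

\subsection{Contractibility}

\begin{thm}\label{thm:contr}
The poset $\T(Y)$ is contractible.
\end{thm}

\begin{proof}
Let $\omega$ be a simple geodesic arc with endpoints in corners. Fix a lift of $\omega$, and let $u_0$ and $u_1$ be the labels at its ends. Measure the \emph{height} of a vertex of $T$ by its distance from $u_0$.

Represent each $x\in\T(Y)$ as in the proof of Lemma \ref{lem:straight}, so that it is in minimal position with $\omega$. The labels along $\omega$ form a path in $T$ from $u_0$ to $u_1$. For any system $\varphi$ transverse to $\omega$, the path of $[\varphi]$ is a subsequence of the path of $\varphi$, because removing a disc, a cup or a bigon only deletes closed subpaths.

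Say that a point of the path \emph{descends} if some later point has smaller height. Let $\mathcal P_m$ consist of those $x$ for which no point of height greater than $m$ descends. These subposets exhaust $\T(Y)$, and $\mathcal P_0$ consists of the elements whose path is the segment $[u_0,u_1]$.

\medskip\noindent\emph{Retracting $\mathcal P_m$ to $\mathcal P_{m-1}$.} Let $m\ge1$ and let $\varphi$ represent $x\in\mathcal P_m$. A \emph{peak} is an interval of $\omega\setminus\Lambda$ whose label $v$ has height $m$ and descends. Both neighboring intervals are labelled by the parent $v^-$ of $v$, since a neighbor of height $m+1$ would descend too. Relabel a thin strip around each peak by $v^-$, equivariantly. This gives a system $\varphi'$, and we put $r(x)=[\varphi']\in\mathcal P_{m-1}$. The map $r$ fixes $\mathcal P_{m-1}$.

All vertices of height $m$ have the same type. Assume it is type $2$; the other case follows by reversing the order. Then $r(x)\le x$. To see that $r$ preserves order, take $x\le y$ in $\mathcal P_m$, realized by $\varphi\le\psi$ in minimal position with $\omega$.

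Let $t$ lie in a peak of $\psi$ with label $v$. At some later point $\psi$ equals $v^-$, and so does $\varphi$, because $v^-$ is minimal. Hence $\varphi(t)$ descends if its height is at least $m$, and it cannot be a child of $v$. Either $\varphi(t)=v^-$, or $t$ lies in a peak of $\varphi$. In both cases $\varphi'(t)=v^-=\psi'(t)$. Taking the strips for $\varphi$ wider than those for $\psi$, we get $\varphi'\le\psi'$ everywhere.

By (P1), each inclusion $\mathcal P_{m-1}\subset\mathcal P_m$ is a homotopy equivalence. So is the inclusion $\mathcal P_0\subset\T(Y)$.

\medskip\noindent\emph{Cutting.} Let $Y_\omega$ be $Y$ cut along $\omega$, with both copies of $\omega$ labelled by $[u_0,u_1]$. A tight system on $Y_\omega$ glues to a tight system on $Y$ in minimal position with $\omega$, since a disc, cup or bigon meeting $\omega$ would make the path backtrack. Minimal position is unique up to isotopy, and can be arranged simultaneously for comparable systems. Hence
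\begin{equation}\label{eq:cut}
\mathcal P_0\cong\T(Y_\omega).
\end{equation}
Thus $\T(Y)\simeq\T(Y_\omega)$.

The poset of a disjoint union is a product, so repeated cutting reduces the theorem to the case of a disc. A disc with at most two marked points has a single tight system. If there are more, the closed boundary path has a backtrack $u,v,u$. Cutting it off gives two discs with fewer marked points, and we finish by induction.
\end{proof}

\subsection{The subcomplex of bounded area}\label{sec:bounded}

Let $\Sigma$ be a $\pi$-surface bounded by $B$. Take for $T$ the Bass--Serre tree of \eqref{eq:amalgam}. Its vertices of type $k$ are the cosets $gF_k$, and its edges are the cosets $gC$. Label the $F_k$-bundle over $B_k$ by the vertex $F_k$, and extend equivariantly. Write $\T=\T(\Sigma)$.

In a system, the part of $\widehat\Sigma$ labelled $F_k$ is an $F_k$-bundle over the type $k$ region. The part of $\widehat\Lambda$ between the labels $F_1$ and $F_2$ is a $C$-bundle over $\Lambda$. So $\Lambda$, oriented as the boundary of the type $2$ region, is a cross-section and has an area. Tightening only deletes closed curves, so it does not increase area. Put
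\[
\T_{\le K}=\{x\in\T:\area(x)\le K\}.
\]

\begin{thm}\label{thm:bounded}
There is $K_0$, depending only on $M$ and on the chosen words, such that $\T_{\le K}$ is contractible whenever $\chi(\Sigma)\ge-M$ and $K\ge K_0$.
\end{thm}

We will show that for a system of large area, the ways to lower the area form a contractible poset. Fix $x\in\T$. Let $\Lambda$ be its cross-section and $Y$ its type $1$ region, which is an $F_1$-surface.

\subsubsection*{Cancelling arcs}

Let $\mathbb T$ be the barycentric subdivision of the Cayley tree of $F_1$, with the midpoints of edges as the vertices of type $1$. Let $\mathbb A\subset\mathbb T$ be the axis of $c_1$, directed from $1$ to $c_1$.

We label the $C$-bundle of any cross-section by vertices of $\mathbb A$. An arc of winding $j$ follows the segment from $1$ to $c_1^j$. A closed curve of non-zero winding follows $\mathbb A$ monotonically. A closed curve of winding zero is constantly labelled by a group element. The number of marked points that this creates is $2|c_1|$ times the area. Each of these marked points, and each corner labelled by a midpoint, is \emph{positive} or \emph{negative} according to whether the boundary orientation follows or opposes the direction of $\mathbb A$.

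Label the intervals of $B_1$ by the segments $[1,u_s]$. Then all of $\partial Y$ is labelled by $\mathbb T$, and $\T(Y)$ is defined. Each lift of a component of $\Lambda$ to $\widehat Y$ is associated with a coset $hC$, and its labels lie on $h\mathbb A$.

The next definition and lemma apply to $Z=Y$, with the tree $\mathbb T$. They also apply to any $C$-surface $Z$ bounded by $\Lambda$ and a second cross-section, with the tree $\mathbb A$.

\begin{defn}
An arc in $Z$ is \emph{internal} if both its ends are on $\Lambda$, and its lifts have the same coset at both ends. A \emph{cancelling arc} is an embedded internal arc from a positive midpoint corner to a negative one, whose lifts have the same label at both ends.

The vertices of the simplicial complex $\A(Z)$ are the isotopy classes of cancelling arcs, with endpoints free to move in their corners. A set of classes is a simplex if it can be realized by disjoint arcs that admit a total order with the following property: at each corner, the arcs ending there appear in increasing order in the direction of the axis.
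\end{defn}

\begin{lem}\label{lem:arcs}
If every $g\in\T(Z)$ has an internal arc, then $\A(Z)$ is contractible.
\end{lem}

\begin{proof}
Consider the pairs $(A,g)$, where $A$ is a simplex of $\A(Z)$ that can be drawn disjointly from $g\in\T(Z)$. The arcs of $A$ then lie in type $1$ zones of $g$. These zones grow as $g$ decreases, so the set of pairs is downward closed.

Fix $A$. By \eqref{eq:cut}, the fiber over $A$ is the poset of tight systems on $Z$ cut along $A$. It is contractible by Theorem \ref{thm:contr}.

Fix $g$, and let $\beta$ be an internal arc of $g$. At the two ends of $\beta$, the boundary crosses the same edge of the same axis in opposite directions. So a parallel copy $\alpha$ of $\beta$ on its type $1$ side is a cancelling arc. If drawn close to $\beta$, it misses any given $A$ that misses $g$. It is then first at both of its corners or last at both, so $A\cup\{\alpha\}$ is a simplex. The fiber over $g$ is therefore a cone.

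Now (P3) gives $\A(Z)\simeq\T(Z)$, which is contractible.
\end{proof}

\begin{lem}\label{lem:band}
There is $K_0$, depending only on $M$ and on the chosen words, such that if $\chi(\Sigma)\ge-M$ and $\area(x)>K_0$, then every $g\in\T(Y)$ has an internal arc.
\end{lem}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $M$ and the words. If $h\mathbb A$ and $h'\mathbb A$ share $|c_1|$ consecutive Cayley edges, then $hC=h'C$. This holds because $c_1$ is neither a proper power nor conjugate to its inverse.

In particular, an annular component of $Y$ between two closed curves of non-zero winding would be a cup of $x$. So the annular components between closed curves of $\Lambda$ carry no marked points, and we discard them. Every remaining component with $\chi\ge0$ meets $B_1$, and $\chi(Y)\ge\chi(\Sigma)$ by \eqref{eq:chi}. Hence the number of remaining components of $\Lambda$ is bounded.

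Call a corner \emph{inner} if it is an interval contained in the interior of $\Lambda$. The number of other corners is bounded. Cut $Y$ along the arcs of $g$, ignoring its closed curves. Give a resulting region $P$ with $m$ sides on these arcs the index $\chi(P)-m/2$. The indices add up to $\chi(Y)$.

A region of positive index is a disc with $m\le1$. Its corner is not inner, because the labelling of $\Lambda$ does not backtrack. So the total positive index is bounded. A region with $m\ge1$ that is neither such a disc nor a rectangle has index at most $-m/6$. It follows that all but a bounded number of corners lie in rectangles with two inner corners.

If the area is large enough, there are $2|c_1|+1$ consecutive corners of this kind. Their rectangles form a band. A lift of the band joins two lifts of components of $\Lambda$ whose axes share $|c_1|$ consecutive Cayley edges. These lifts have the same coset, so the arcs of the band are internal.
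\end{proof}

\subsubsection*{Lowering the area}

\begin{prop}\label{prop:link}
If $\chi(\Sigma)\ge-M$ and $\area(x)>K_0$, then the poset
\[
\mathcal L=\{y\in\T:y\ge x,\ \area(y)<\area(x)\}
\]
is contractible.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:arcs} and \ref{lem:band}, $\A(Y)$ is contractible. We show that the identity of $\mathcal L$ factors through it up to homotopy.

Let $A$ be a simplex of $\A(Y)$. A lift of one of its arcs has the same coset $hC$ at both ends, so both ends abut zones of $x$ labelled $hF_2$. Relabel a thin band around the arc by $hF_2$. Doing this equivariantly for all the arcs gives a system $\varphi_A$ on $\Sigma$ with $[\varphi_A]\ge x$.

The cross-section of $\varphi_A$ inherits a labelling by $\mathbb A$, constant along the sides of the bands, with the same marked points as $\Lambda$. Let $\alpha$ be the largest arc of $A$. Along the boundary orientation, $\alpha$ is the first arc at its negative corner and the last at its positive corner. So one component of the new cross-section passes a negative marked point, follows $\alpha$, and then passes a positive marked point. These two points cancel in its winding, so $\area(\varphi_A)<\area(x)$. Thus $\Psi(A)=[\varphi_A]$ is an order preserving map from the face poset of $\A(Y)$ to $\mathcal L$.

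For $y\in\mathcal L$, let $N_y\subset Y$ be the $C$-surface between $x$ and $y$. Its boundary has more marked points on $\Lambda$ than on the cross-section of $y$. So every system on $N_y$ has an arc with both ends on $\Lambda$, and such an arc is internal. By Lemma \ref{lem:arcs}, $\A(N_y)$ is contractible.

Since $y$ has no nullhomotopic curve, $N_y$ is $\pi_1$-injective in $Y$. Therefore $\A(N_y)$ embeds as a subcomplex of $\A(Y)$. These subcomplexes increase with $y$. By (P4), there is a map $\Theta\colon\mathcal L\to\A(Y)$ that sends every simplex with largest vertex $y$ into $\A(N_y)$.

If $A\subset N_y$, then $\Psi(A)\le y$. So both $\Psi\Theta$ and the identity send every simplex with largest vertex $y$ into the cone $\mathcal L_{\le y}$. By (P4) they are homotopic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Let $K>K_0$ and apply (P2) to the inclusion $\T_{\le K-1}\subset\T_{\le K}$. The fiber at $x$ has a least element if $\area(x)<K$. If $\area(x)=K$, it is contractible by Proposition \ref{prop:link}. All these inclusions are therefore homotopy equivalences, and their union $\T$ is contractible by Theorem \ref{thm:contr}.
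\end{proof}

\section{The action of $\MCG(f)$ on the complex}\label{sec:action}

\subsection{An equivariant Euler characteristic formula}

\begin{lem}\label{lem:L2}
Let $\Gamma$ act on a contractible simplicial complex, so that each stabilizer $\Gamma_\sigma$ fixes its simplex pointwise. Suppose that $\sum_{[\sigma]}\sum_qb_q^{(2)}(\Gamma_\sigma)<\infty$, where $[\sigma]$ runs over the orbits of simplices. Then $\ct(\Gamma)$ is defined and equals $\sum_{[\sigma]}(-1)^{\dim\sigma}\ct(\Gamma_\sigma)$.
\end{lem}

\begin{proof}
Let $\mathcal N\Gamma$ be the group von Neumann algebra. The equivariant homology spectral sequence is
\[
E^1_{pq}=\bigoplus_{[\sigma]:\,\dim\sigma=p}H_q(\Gamma_\sigma;\mathcal N\Gamma)\Longrightarrow H_{p+q}(\Gamma;\mathcal N\Gamma).
\]
The summand of $\sigma$ has dimension $b_q^{(2)}(\Gamma_\sigma)$, and dimension is additive in exact sequences and direct sums \cite[Theorems 6.7 and 6.54]{Lu}. So the first page has finite total dimension, and its alternating sum is unchanged on passing to the limit.
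\end{proof}

\subsection{Stabilizers of simplices}

The group $\Gamma=\MCG(f)=\Aut(\Sigma)$ acts on $\T$, preserving order and area. Call a chain \emph{regular} if all its cross-sections are regular.

\begin{lem}\label{lem:orbits}
The stabilizer of a chain that is not regular is $L^2$-acyclic. The orbits of regular chains correspond bijectively to the layered surfaces $\bS$ that glue to $\Sigma$. The correspondence preserves length and area, and the stabilizer of the chain is $\Aut(\bS)$.
\end{lem}

\begin{proof}
Realize the chain as in Lemma \ref{lem:straight}. Its closed curves of winding zero are homotopically non-trivial and have trivial holonomy. Their Dehn twists therefore lie in the stabilizer. If there is such a curve, they generate an infinite normal abelian subgroup, and (L2) applies.

Cutting along a regular chain gives a layered surface. Conversely, the cross-sections of a layered surface define systems $\varphi_0\le\cdots\le\varphi_\kappa$. Their closed curves have non-zero winding, so none is nullhomotopic. Suppose that some $\varphi_i$ had a cup. All curves inside it would be parallel, and crossing it would give a closed path in the subdivided tree. A backtrack in this path would be a cup in one of the pieces. So the systems are tight. They form a strict chain because no $N_i$ is a product.

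The uniqueness in Lemma \ref{lem:straight} now gives the bijection, and shows that $\Aut(\bS)$ maps onto the stabilizer. The space of arc and curve systems isotopic to a given one, with no nullhomotopic curves, is contractible \cite{Gra}. So an automorphism of $\bS$ that is isotopic to the identity on $\Sigma$ is isotopic to it through automorphisms of $\bS$. This gives injectivity.
\end{proof}

The next lemma applies the argument of \cite[Lemmas 4.7 and 4.8]{MP} to all the pieces at once.

\begin{lem}\label{lem:pieces}
If $\bS$ is an open layered surface, then the $L^2$-Betti numbers of $\Aut(\bS)$ have finite sum and $\ct(\Aut(\bS))$ is an integer. Given $K$ and $M$, the group $\Aut(\bS)$ is $L^2$-acyclic for all but finitely many open $\bS$ with $\area(\bS)\le K$ and $\chi(\Sigma)\ge-M$.
\end{lem}

\begin{proof}
Label the boundary of each piece by the subdivided Cayley tree of its group, as in Section \ref{sec:bounded}. On closed curves, use the monotone maps chosen in Section \ref{sec:layer}. The labels are then preserved by the finite groups $W(o_i)$. Hence $G=\Aut(\bS)$ acts on the poset $\mathcal Z=\prod_{\text{pieces }Y}\T(Y)$, which is contractible by Theorem \ref{thm:contr}. Let $G_0$ be the subgroup of finite index in \eqref{eq:exact}.

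Call a chain of $\mathcal Z$ \emph{filling} if its realization cuts every piece into discs. By Alexander's lemma, the $G_0$-stabilizer of a filling chain is trivial, so its $G$-stabilizer is finite. That stabilizer is in fact trivial, because $G\le\MCG(\Sigma)$ and $\MCG(\Sigma)$ is torsion-free \cite[Corollary 7.3]{FM}.

If a chain is not filling, take the curves parallel to the boundaries of its non-disc regions. They are homotopically non-trivial. They have trivial holonomy, because the groups act freely on their trees. Their twists generate an infinite normal abelian subgroup of the $G_0$-stabilizer. By (L2) and (L1), the $G$-stabilizer is $L^2$-acyclic.

A filling chain has no closed curves. Together with the pieces, it is therefore determined by its matchings of the marked points. Its length is bounded by Lemma \ref{lem:straight}. Given $K$ and $M$, there are finitely many possible sequences of cross-sections, and the Euler characteristics of the pieces are bounded. So, up to isomorphism, there are finitely many pairs consisting of $\bS$ and a filling chain.

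Apply Lemma \ref{lem:L2} to the action on $\mathcal Z$. It shows that $\ct(G)$ is a finite sum of signs. If there is no filling chain, the first page of the spectral sequence has dimension zero, and $G$ is $L^2$-acyclic.
\end{proof}

\subsection{Proof of Theorem \ref{thm:single}}

Take $K_0$ from Theorem \ref{thm:bounded}, and let $K\ge K_0$. Then $\Gamma$ acts on the contractible complex $\T_{\le K}$. By Lemmas \ref{lem:orbits} and \ref{lem:pieces}, the hypothesis of Lemma \ref{lem:L2} holds. Chains that are not regular contribute nothing, and the regular chains give
\[
\ct(\Gamma)=\sum_{\bS}(-1)^{\kappa(\bS)}\ct(\Aut(\bS))\in\mathbb Z.
\]
This proves Theorem \ref{thm:single}, and with it Theorems \ref{thm:amalgam} and \ref{thm:main} and the first assertion of Theorem \ref{thm:stab}.\qed

\subsection{Incompressible maps}

Suppose that $f$ is incompressible. Then every chain of $\T$ is regular. The pieces are $\pi_1$-injective in $\Sigma$, so every chain of every poset $\mathcal Z$ is filling. By the finiteness in the proof of Lemma \ref{lem:pieces}, $\Gamma$ has finitely many orbits of simplices in $\T_{\le K}$, and each stabilizer acts freely and cocompactly on its contractible complex $\mathcal Z$.

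A group has a finite classifying space if it acts cocompactly on a contractible complex, with stabilizers that fix their cells and have finite classifying spaces \cite[\S7.3]{Geo}. For such a group, $\ct$ is the ordinary Euler characteristic, by Lemma \ref{lem:L2} applied to the universal cover. This completes the proof of Theorem \ref{thm:stab}.\qed

\section{Further consequences}\label{sec:appl}

In this section $\pi=\pi_1(S)$.

\subsection{Gaussian fluctuations}

\begin{proof}[Proof of Corollary \ref{cor:gauss}]
A joint moment of the traces and their conjugates is $\Tr_{\bg}(n)$ for a tuple of non-trivial elements $\delta_i^{\pm j}$. No admissible surface contains a disc. By Theorem \ref{thm:main}, the limit of the moment is the total weight of the unions of annuli.

In $\pi$, centralizers of non-trivial elements are cyclic, and no non-trivial element is conjugate to its inverse. So an annulus must join $\delta_i^j$ to $\delta_i^{-j}$. There are $j$ classes of such annuli, indexed by $\langle\delta_i\rangle/\langle\delta_i^j\rangle$, and each has trivial stabilizer. The limit is thus given by Wick's formula for independent complex Gaussians of variance $j$. These are determined by their moments.
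\end{proof}

\subsection{Stable commutator length}\label{sec:scl}

If $f$ is $\pi_1$-injective, then $\MCG(f)$ is trivial, as in \cite[Lemma 5.1]{MP}. Indeed, an element of $\MCG(f)$ then preserves the homotopy class of every path between base points, so it is isotopic to the identity.

For $1\ne\gamma\in[\pi,\pi]$, the stable commutator length $\mathrm{scl}(\gamma)$ is the infimum of $-\chi(\Sigma)/(2\sum_ij_i)$ over surfaces admissible for $\gamma^{j_1},\ldots,\gamma^{j_\ell}$ with all $j_i>0$. A surface attaining the infimum is \emph{extremal}, and extremal surfaces are $\pi_1$-injective \cite[Chapter 2]{Cal}.

\begin{cor}\label{cor:scl}
For $1\ne\gamma\in[\pi,\pi]$,
\[
\mathrm{scl}(\gamma)\le\inf_{\ell,\ j_1,\ldots,j_\ell>0}\ \liminf_{n\to\infty}\frac{-\log_n|\Tr_{\gamma^{j_1},\ldots,\gamma^{j_\ell}}(n)|}{2(j_1+\cdots+j_\ell)}.
\]
Equality holds if $\gamma$ has an extremal surface.
\end{cor}

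\begin{proof}
We follow \cite[\S5.1]{MP}. The inequality comes from Corollary \ref{cor:cl}. If an extremal surface exists, then every admissible surface with the same boundary and maximal Euler characteristic is extremal. Each of these has trivial stabilizer, so the coefficient of $n^{\chi_{\max}}$ in \eqref{eq:main} is positive.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{enumerate}
\item Does equality always hold in Corollary \ref{cor:scl}? We prove it only when an extremal surface exists.
\item For a general amalgam \eqref{eq:amalgam}, we treat only the truncated integrals. Does the heat kernel limit exist for large $n$, and does it have the expansion of Theorem \ref{thm:amalgam}?
\item Does Theorem \ref{thm:amalgam} extend to torsion-free hyperbolic one-relator groups that do not split over a cyclic subgroup?
\end{enumerate}

\begin{thebibliography}{CMR}
\bibitem[AB]{AB} M. F. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983).
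\bibitem[Bj]{Bj} A. Bj\"orner, \emph{Topological methods}, in Handbook of Combinatorics, Elsevier, 1995.
\bibitem[Cal]{Cal} D. Calegari, \emph{scl}, MSJ Memoirs 20, 2009.
\bibitem[CMR]{CMR} S. Cordes, G. Moore and S. Ramgoolam, \emph{Large $N$ 2D Yang--Mills theory and topological string theory}, Comm. Math. Phys. 185 (1997).
\bibitem[Dah]{Dah} A. Dahlqvist, \emph{Large $N$ limit of Wilson loops on orientable closed surfaces in the light of Koike--Schur--Weyl duality and spin networks}, arXiv:2603.11374.
\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A Primer on Mapping Class Groups}, Princeton University Press, 2012.
\bibitem[Geo]{Geo} R. Geoghegan, \emph{Topological Methods in Group Theory}, Springer, 2008.
\bibitem[Gol]{Gol} W. M. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).
\bibitem[Gra]{Gra} A. Gramain, \emph{Le type d'homotopie du groupe des diff\'eomorphismes d'une surface compacte}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973).
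\bibitem[GT]{GT} D. J. Gross and W. Taylor, \emph{Twists and Wilson loops in the string theory of two-dimensional QCD}, Nuclear Phys. B 403 (1993).
\bibitem[GLM]{GLM} R. Guralnick, M. Larsen and C. Manack, \emph{Low degree representations of simple Lie groups}, Proc. Amer. Math. Soc. 140 (2012).
\bibitem[Koi]{Koi} K. Koike, \emph{On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters}, Adv. Math. 74 (1989).
\bibitem[L\'ev]{Lev} T. L\'evy, \emph{A combinatorial formula for Wilson loop expectations on compact surfaces}, arXiv:2603.08509.
\bibitem[L\"u]{Lu} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.
\bibitem[Ma1]{Ma1} M. Magee, \emph{Random unitary representations of surface groups I: asymptotic expansions}, arXiv:2101.00252.
\bibitem[Ma2]{Ma2} M. Magee, \emph{Random unitary representations of surface groups II: the large $n$ limit}, arXiv:2101.03224.
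\bibitem[MP]{MP} M. Magee and D. Puder, \emph{Matrix group integrals, surfaces, and mapping class groups I: $\U(n)$}, Invent. Math. 218 (2019); arXiv:1802.04862.
\bibitem[MS]{MS} M. Magee and M. de la Salle, \emph{Strong asymptotic freeness of Haar unitaries in quasi-exponential dimensional representations}, arXiv:2409.03626.
\bibitem[Qui]{Qui} D. Quillen, \emph{Homotopy properties of the poset of nontrivial $p$-subgroups of a group}, Adv. Math. 28 (1978).
\bibitem[Sen]{Sen} A. N. Sengupta, \emph{The volume measure for flat connections as limit of the Yang--Mills measure}, J. Geom. Phys. 47 (2003).
\bibitem[Wit]{Wit} E. Witten, \emph{On quantum gauge theories in two dimensions}, Comm. Math. Phys. 141 (1991).
\end{thebibliography}

\end{document}
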